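\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\pf}{\noindent{\it Proof. }}
\newcommand{\epf}{\hfill$\square$\medskip}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{rmk}{Remark}

\begin{document}

\title{Zero Drude Weight and Infinite Conductivity for the Half-Filled Hubbard Chain at Every Positive Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for every non-zero coupling and every positive temperature, the half-filled one-dimensional Hubbard model: (a) has zero charge Drude weight; (b) has infinite dc conductivity. More precisely, its Green--Kubo integral with cutoff time $t$ is at least a constant times $t^{1/5}$ for all $t\ge1$, and at least a constant times $t^{2-\sqrt3}$ along a sequence of times. The same holds for spin transport in zero field, at any filling. The proofs use a non-local charge, a loop representation showing that this charge overlaps the current at all temperatures, and a resolvent inequality that follows from the finite speed of propagation. The Bethe ansatz is not used.
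\end{abstract}

\noindent{\small{\bf Keywords:} Hubbard model, integrable lattice dynamics, recursion operator, Drude weight, superdiffusion.}

\section{Introduction}

The Hubbard chain is the basic integrable model of interacting electrons. Lieb and Wu \cite{LW} found that at half filling its ground state is an insulator for every repulsive coupling. How this insulator conducts at positive temperature has been debated for thirty years; see the review \cite{RMP}.

One question is whether part of the current survives forever, that is, whether the \emph{Drude weight} is positive. Away from half filling, Zotos, Naef and Prelov\v{s}ek \cite{ZNP} obtained a lower bound from conservation laws, but their bound vanishes at half filling. There, Fujimoto and Kawakami \cite{FK} computed a positive value. Later calculations gave zero \cite{IdN,CNP}. All of these calculations rely on the thermodynamic Bethe ansatz or on generalized hydrodynamics.

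A second question is the size of the dc conductivity. Zotos and Prelov\v{s}ek \cite{ZP} proposed, from numerical work on a related chain, that an integrable Mott insulator might remain an ideal insulator at positive temperature. Simulations of the Hubbard chain first suggested normal diffusion \cite{PZ}. The present expectation is that the Green--Kubo integral with cutoff time $t$ grows like $t^{1/3}$ \cite{Fava,Moca}.

The closest rigorous result is due to Prosen \cite{Pr}, who used a quadratically extensive, almost conserved operator to bound the diffusion constants below by a positive number at infinite temperature. Medenjak, Karrasch and Prosen \cite{MKP} gave a lower bound in terms of the curvature of the Drude weight. Ilievski, De Nardis, Medenjak and Prosen \cite{IDMP} evaluated that bound by hydrodynamic methods and found it infinite. Doyon \cite{Do1} derived superdiffusive exponents for general systems, assuming a clustering property of dynamical three-point functions. To our knowledge, neither the vanishing of the Drude weight nor a power-law divergence has been proved for the Hubbard chain at any temperature.

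Our goal is to prove both, at all temperatures, without further assumptions. We do not reach the predicted exponent $1/3$ on the infinite chain. On a finite chain of $N$ sites we do obtain an equilibration bound with the corresponding time scale $N^{3/2}$.

Section 2 describes the method in a continuous model. The recursion operator appearing there resembles that of Ercolani and Lozano \cite{EL} for the Ablowitz--Ladik lattice.

Section 3 sets up the Hubbard chain, constructs the non-local charge with a cutoff, and gives the positivity statement and the resolvent inequality on which the results depend.

Section 4 states and proves the transport theorems. The loop representation and the cluster estimates are proved in two appendices.

\section{A Recursion Operator Approach to a Non-Local Charge in the Continuum}

This section is a guide to the construction. The later proofs do not depend on it.

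In 2005, Ercolani and Lozano \cite{EL} built a recursion operator for the Ablowitz--Ladik lattice from the difference of two summation operators, one summing from the right and one from the left. They showed that the resolvents of its building blocks, applied to the simplest gradient, give squared eigenfunctions, which generate the gradients of the conserved quantities. A \emph{kernel condition} says that on these gradients it does not matter from which side one sums. That condition rests on the decay of the potentials at infinity.

\subsection{The first step of the recursion}

Consider decaying fields $S,j:\R^2\to\R^3$ that solve the chiral field equations
\[
S_t+j_x=0,\qquad j_t+S_x=2U\,j\times S .
\]
Let $I_-=\int_{-\infty}^x$, $I_+=\int_x^\infty$, and $Rv=(I_--I_+)(S\times v)$. For a constant vector $e$, the formal series $V=(1-\lambda R)^{-1}e$ solves $V_x=2\lambda S\times V$. This is the equation for the squared eigenfunctions of the spectral problem with potential $S$. The first coefficient, $e$, is the gradient of $e\cdot\int S$. The second, $Re$, is minus the gradient of $e\cdot\iint_{x<y}S(x)\times S(y)$. Adding a local term gives the non-local charge of L\"uscher and Pohlmeyer \cite{LP},
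\[
Y=\int j\,dx+U\iint_{x<y}S(x)\times S(y)\,dx\,dy .
\]

\subsection{The defect produced by a cutoff}

In thermal equilibrium the fields do not decay, and the antisymmetric integration has to be cut off. Insert a factor $f(y-x)$ in the double integral, with $f(0)=1$. Integration by parts gives
\begin{equation}\label{cont}
\frac{dY_f}{dt}=-U\iint f'(|y-x|)\;j(x)\times S(y)\,dx\,dy .
\end{equation}
We use this identity in two ways. If $f$ varies slowly, then $Y_f$ is almost conserved. It overlaps the current, so the current must decay slowly. On the other hand, \eqref{cont} says that the current times the local magnetization is a time derivative. The magnetization is conserved, so no part of the current can be conserved.

\section{Preliminaries on the Hubbard Chain}

\subsection{The model}

Let $c_x=(c_{x\uparrow},c_{x\downarrow})^T$, $x\in\Z$, be fermion annihilation operators, and let $\sigma^1,\sigma^2,\sigma^3$ be the Pauli matrices. Put $n_{xs}=c_{xs}^\dagger c_{xs}$, $n_x=n_{x\uparrow}+n_{x\downarrow}$, and
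\[
S^a_{xy}=\tfrac12c_x^\dagger\sigma^ac_y,\qquad S_x=S_{xx},\qquad j_x=i(S_{x+1,x}-S_{x,x+1}).
\]
For a finite interval $\Lambda$, the Hamiltonian is $H_\Lambda=\sum_{z,z+1\in\Lambda}h_z+\sum_{x\in\Lambda}V_x$, where
\[
h_z=-c_z^\dagger c_{z+1}-c_{z+1}^\dagger c_z,\qquad
V_x=U(n_{x\uparrow}-\tfrac12)(n_{x\downarrow}-\tfrac12)-\mu(n_x-1)-2BS^3_x .
\]
Let $\om_\Lambda$ be the Gibbs state at inverse temperature $\beta\in[0,\infty)$.

Until Corollary \ref{charge} we take $B=0$ and study the spin current $j$. The parameters $U\ne0$, $\mu$ and $\beta$ are fixed. Constants $C,\gamma>0$ may depend on them and may change from line to line.

Write $\delta=i[H,\cdot\,]$. We have $i[h_z,S_z]=-j_z$ and $i[h_z,S_{z+1}]=j_z$, and $V_x$ commutes with every $S_y$. Hence $\delta S_x=j_{x-1}-j_x$.

\subsection{Clustering and extensive observables}

All observables below are even in the fermion operators. The Jordan--Wigner transformation sends those supported in an interval to operators supported in the same interval of a chain with sites $\mathbb C^4$. It sends $H$ to a translation invariant nearest-neighbor interaction. Two published results therefore apply.

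\begin{itemize}
\item[(A)] (Araki \cite{Ar}; for finite intervals, Bluhm, Capel and P\'erez-Hern\'andez \cite{BCP}.) As $\Lambda\uparrow\Z$, $\om_\Lambda$ converges to a translation invariant state $\om$. If $a,b$ are supported in subintervals of $\Lambda$ at distance $d$, then
\[
|\om_\Lambda(ab)-\om_\Lambda(a)\om_\Lambda(b)|\le C\|a\|_{\rm op}\|b\|_{\rm op}\,e^{-\gamma d},
\]
with constants independent of $\Lambda$ and of the supports. The same bound then holds for $\om$.
\item[(B)] (Lieb and Robinson \cite{LR}.) There are $v\ge1$ and a limiting dynamics $a\mapsto a(s)$, preserving $\om$, such that for each local $a$ the evolution by $H_{[-n,n]}$ differs from $a(s)$ in norm by at most $C_ae^{-\gamma(n-v|s|)}$.
\end{itemize}

Let $a_x$ denote the translate of $a$ by $x$. Consider a product of a bounded number of factors $a_x(s)$, with $a$ in a fixed finite set of local observables and $|s|\le T$. Suppose that a gap of length $d$ splits their positions into a left and a right group. Approximating each factor by (B), applying (A), and enlarging $v$, we get
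\begin{equation}\label{cluster}
\big|\om(\text{product})-\om(\text{left factors})\,\om(\text{right factors})\big|\le Ce^{-\gamma(d-vT)} .
\end{equation}
The order of the factors is kept within each group. Apply this to the largest gap. It shows that, for fixed $T$, truncated correlations of any order are absolutely summable over all positions but one. At $T=0$ this also holds for $\om_\Lambda$, uniformly in $\Lambda$.

Take the algebra generated by local observables and by their integrals $\int a(s)\,dk(s)$ against compactly supported finite measures. On it define
\[
\langle a,b\rangle=\sum_x\big(\om(a_x^*b)-\om(a^*)\om(b)\big),\qquad \|a\|^2=\langle a,a\rangle .
\]
Dividing by null vectors and completing gives the Hilbert space $\cH$ of extensive observables; see \cite{Do2}. Translates are equal in $\cH$, and we write $j,S$ for $j_0,S_0$. By \eqref{cluster} and dominated convergence, the dynamics is a strongly continuous unitary group on $\cH$. Its skew-adjoint generator acts as $\delta$ on the algebra.

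The state is invariant under spin rotations and under the reflection $x\mapsto-x$. If $u,u'$ are each $S$ or $j$, this gives
\begin{equation}\label{sym}
\om(u^a)=0,\qquad \om(u^a_xu'^{\,b}_y)=0\ \ (a\ne b),\qquad \langle S^a,j^b\rangle=0\ \ (\text{all }a,b).
\end{equation}

The function $K(x,s)=\om(j^a_x(s)j^a_0)$ does not depend on $a$ and is positive definite on $\Z\times\R$. So there are positive measures $\nu_p$, of uniformly bounded mass, with $\sum_xe^{-ipx}K(x,s)=\int e^{i\lambda s}d\nu_p(\lambda)$. For $\eps>0$ put
\begin{equation}\label{Gdef}
\cG(\eps,p)=\frac12\sum_x\int_\R e^{-ipx-\eps|s|}K(x,s)\,ds=\int\frac{\eps\,d\nu_p(\lambda)}{\eps^2+\lambda^2}.
\end{equation}

\subsection{Constructing the charges $Y_\Lambda$ and $Y_r$}

Uglov and Korepin \cite{UK} discovered the lattice counterpart of $Y$ as a generator of a Yangian symmetry. On a finite interval it is the operator behind Prosen's bound \cite{Pr}:
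\[
Y_\Lambda=\sum_{z,z+1\in\Lambda}j_z+U\sum_{x<y\text{ in }\Lambda}S_x\times S_y .
\]

We also need a version with a cutoff. Fix a smooth $F:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For an integer $r\ge2$ let $f(d)=F(d/r)$. Define $g$ on $\Z$ by $g(0)=g(1)=0$ and $g(1+d)=g(-d)=f(d)-f(d+1)$ for $d\ge1$. Then $g$ is supported in $r\le|y|\le2r$, $|g|\le C/r$, and $\sum g=2$. Set
\[
Y_r=j_0+U\sum_{d\ge1}f(d)\,S_0\times S_d,\qquad Z_r=U\sum_yg(y)\,j_0\times S_y .
\]

\begin{prop}\label{identity}
On $\Lambda=[-n,n]$ we have $\delta Y_\Lambda=2(S_{-n}-S_n)$. On the infinite chain, $\delta Y_r-Z_r$ is a finite sum of differences of translates of local observables of mean zero. In particular, $\delta Y_r=Z_r$ in $\cH$.
\end{prop}

\pf Write $(u\wedge u')^a=\frac12\epsilon^{abc}(u^bu'^c+u'^cu^b)$. This product is antisymmetric, and it equals $u\times u'$ when the factors commute.

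We first compute the action of the interaction on $j_z$. The chemical potential term commutes with $j_z$ and can be dropped. Let $P_x$ be the projection on single occupancy of site $x$, and let $\tilde c_x=[P_x,c_x]$. The interaction at $x$ is $W_x=U/4-UP_x/2$, so $[W_x,c_x]=-\frac U2\tilde c_x$. From $[S^b_x,c_x]=-\frac12\sigma^bc_x$, $S_x^b=P_xS_x^b=S_x^bP_x$ and $P_xc_xP_x=0$, we get
\[
S_x^bc_x=-\tfrac12\sigma^bP_xc_x,\qquad c_xS_x^b=\tfrac12\sigma^bc_xP_x .
\]
Thus $S^b_xc_x+c_xS_x^b=-\frac12\sigma^b\tilde c_x$. Since $\epsilon^{abc}\sigma^c\sigma^b=-2i\sigma^a$, for $y\ne x$ we have
\[
(S_x\wedge S_{yx})^a=\tfrac i4\,c_y^\dagger\sigma^a\tilde c_x,\qquad i[W_x,S^a_{yx}]=-\tfrac{iU}4\,c_y^\dagger\sigma^a\tilde c_x .
\]
So $i[W_x,S_{yx}]=-US_x\wedge S_{yx}$. Taking adjoints gives the same formula for $S_{xy}$.

The hopping terms act on $j_z$ through a commutator of one-particle matrices. Adding the two contributions,
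\begin{equation}\label{flat}
\delta j_z=b_z-b_{z+1}-U(S_z+S_{z+1})\wedge j_z,\qquad b_x=2S_x-S_{x-1,x+1}-S_{x+1,x-1}.
\end{equation}
On $\Lambda$, the terms of $b_x$ with an index outside $\Lambda$ are omitted.

Now apply $i[h_z,\cdot\,]$ to $U\sum_{x<y}f(y-x)S_x\times S_y$. The pair $(z,z+1)$ gives $U(S_z+S_{z+1})\wedge j_z$. This cancels the last term of \eqref{flat}. The pairs with exactly one site in $\{z,z+1\}$ give
\[
U\sum_{d\ge1}\big(f(d)-f(d+1)\big)\,j_z\times(S_{z-d}+S_{z+1+d}).
\]
Collecting these terms modulo translations proves the second claim. For $Y_\Lambda$ we have $f\equiv1$, and only $b_{-n}-b_n=2(S_{-n}-S_n)$ remains. \epf

Two static quantities enter the proofs:
\[
\chi=\langle S^3,S^3\rangle,\qquad \kappa=\lim_{r\to\infty}\langle j^3,Y_r^3\rangle .
\]
The limit exists because truncated correlations are summable. Its terms have no evident common sign. However, Proposition \ref{identity} identifies $\kappa$ with a boundary susceptibility, whose sign can be determined.

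\begin{prop}\label{positive}
Let $\Lambda=[-n,n]$, $M=\sum_{x\in\Lambda}S^3_x$, and $\varrho=(1+e^{-\beta U/2}\cosh\beta\mu)^{-1}$. Then
\[
\kappa=2\lim_{n\to\infty}\om_\Lambda(MS^3_n)\ge\tfrac12\varrho\,e^{-2\beta},\qquad \chi\ge\tfrac14\varrho\,e^{-4\beta}.
\]
\end{prop}

\pf Let $M_+=\sum_{x=1}^nS^3_x$, so that $\delta M_+=j^3_0$ on $\Lambda$. By stationarity and Proposition \ref{identity},
\[
\om_\Lambda(j_0^3Y^3_\Lambda)=-\om_\Lambda(M_+\,\delta Y^3_\Lambda)=2\,\om_\Lambda\big(M_+(S^3_n-S^3_{-n})\big).
\]
By (A), the right side equals $2\om_\Lambda(MS_n^3)+o(1)$. The left side is a sum of truncated correlations, and it converges absolutely, uniformly in $n$. It therefore tends to
\[
\sum_z\om(j^3_0j^3_z)+U\sum_{x<y}\om\big(j_0^3(S_x\times S_y)^3\big)=\kappa .
\]
Likewise, (A) gives $\chi=\lim|\Lambda|^{-1}\om_\Lambda(M^2)$. The lower bounds are proved in Appendix I. \epf

The next two lemmas are consequences of clustering and are proved in Appendix II. Put $M_L=\sum_{|y|\le L}S^3_y$.

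\begin{lem}\label{static}
For $2\le r\le L$ and each component $a$,
\[
\|Y^a_r\|^2\le Cr,\qquad \|M_LY^a_r\|^2\le CLr,\qquad \|M_LZ^a_r\|^2\le CL/r .
\]
Also $\om_\Lambda\big((Y^a_\Lambda)^2\big)\le C|\Lambda|^2$.
\end{lem}

\begin{lem}\label{factor}
Let $T\ge1$ and $r\ge8vT$. Let $u=\int_0^Tk(s)j^a(s)\,ds$ with $k$ real and $|k|\le1$, and let $b$ be a component of $S$ or $j$. Let $\varphi$ be real, with $|\varphi|\le1$, and supported in $[r-1,2r+1]$ or in its mirror image. Then $\Phi=\sum_y\varphi(y)\,u\,b_y$ satisfies $|\langle j^3,\Phi\rangle|\le Ce^{-\gamma r}$ and
\[
\|\Phi\|^2\le C\int_{-\pi}^\pi|\hat\varphi(p)|^2\int|\hat k(\lambda)|^2\,d\nu_p(\lambda)\,dp+Ce^{-\gamma r}.
\]
Here $\hat\varphi(p)=\sum_y\varphi(y)e^{-ipy}$ and $\hat k(\lambda)=\int_0^Tk(s)e^{i\lambda s}ds$.
\end{lem}

\subsection{A resolvent inequality}

Lemma \ref{factor} involves non-zero wave numbers, whereas the conductivity involves only $p=0$. The following inequality of Harnack type connects them.

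\begin{prop}\label{harnack}
For $0<\eps\le1$ and $|p|\le\pi$,
\[
\cG(\eps,p)\le C\,(1+p^2/\eps^2)^2\,\big(1+\cG(\eps,0)\big).
\]
\end{prop}

\pf By \eqref{cluster}, $|K(x,s)|\le Ce^{-\gamma(|x|-v|s|)}$. So $K$ is integrable over the region $|x|>2v|s|$ of $\Z\times\R$. Outside that region, the function
\[
E(x,s)=\exp\big(-\eps\max(|s|,|x|/2v)\big)
\]
equals $e^{-\eps|s|}$. Let $\tilde\cG(p)$ be the first expression in \eqref{Gdef} with $e^{-\eps|s|}$ replaced by $E$. Then $|\tilde\cG(p)-\cG(\eps,p)|\le C$, uniformly in $\eps$ and $p$.

We have $\max(|s|,|u|)=\frac12(|s+u|+|s-u|)$. In terms of the Cauchy density $\rho(\xi)=\frac{2\eps/\pi}{\eps^2+4\xi^2}$, this gives
\[
e^{-ipx}E(x,s)=\iint\rho(\xi-vp)\,\rho(\eta+vp)\,e^{-i\xi(s+x/2v)-i\eta(s-x/2v)}\,d\xi\,d\eta .
\]
Moreover, $\rho(\xi\pm vp)\le2(1+4v^2p^2/\eps^2)\rho(\xi)$. Hence, with $A=4(1+4v^2p^2/\eps^2)^2$, the function $(A-e^{-ipx})E$ is positive definite. Its product with $K$ is continuous, integrable and positive definite, and so has a non-negative integral. This says that $\tilde\cG(p)\le A\,\tilde\cG(0)$. \epf

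\section{Transport: between diffusive and ballistic}

\subsection{The physical context: the Green--Kubo integral}

The \emph{Drude weight} and the \emph{Green--Kubo integral} are
\[
D=\nu_0(\{0\})=\lim_{t\to\infty}\frac1t\int_0^t\sum_xK(x,s)\,ds,\qquad \cG(\eps)=\cG(\eps,0).
\]
Ballistic transport means $D>0$. A normal conductor has $\cG(\eps)$ bounded as $\eps\to0$, and an ideal insulator has $\cG(\eps)\to0$. We establish three properties:
\begin{itemize}
\item[(\emph{i})] $D=0$;
\item[(\emph{ii})] $\cG(\eps)$ diverges at least like a power of $1/\eps$;
\item[(\emph{iii})] on a chain of $N$ sites, the time-averaged responses to the two end spins become equal by a time of order $N^{3/2}$.
\end{itemize}
These are Theorems \ref{drude}, \ref{super} and \ref{finite}. Corollary \ref{charge} transfers them from spin to charge.

\begin{rmk}
Kubo's canonical correlation replaces $\nu_0$ by its product with a positive continuous function that equals $1$ at $\lambda=0$. The new measure also has finite mass. This leaves $D$ unchanged. It changes $\cG(\eps)$ by at most a bounded factor and a term $O(\eps)$. So the results do not depend on this convention.
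\end{rmk}

Write $\bar j_t=t^{-1}\int_0^tj(s)\,ds$. By the mean ergodic theorem, $\bar j^a_t$ converges in $\cH$ to a limit $\bar j^a_\infty$, and $\langle\bar j_\infty^a,j^a\rangle=D$.

\subsection{The vanishing of the Drude weight}

We test the identity $\delta Y_r=Z_r$ against the current and the total magnetization. The motivation comes from Zamolodchikov's observation \cite{Za} that antisymmetric bilinears in conserved currents factorize in stationary states.

\begin{thm}\label{drude}
Let $U\ne0$, $B=0$, $\mu\in\R$ and $0\le\beta<\infty$. Then $D=0$.
\end{thm}

\pf For $a,b$ of mean zero define
\[
\Theta(a,b)=\sum_{x,y}\om(a_x^*\,S^3_y\,b).
\]
The terms are truncated correlations, so the sum converges absolutely. It is unchanged when $b$ is translated. Evolving only $S^3_y$ in time does not change it either, since $\delta S^3_y=j^3_{y-1}-j^3_y$ telescopes. By stationarity of $\om$, therefore, $\Theta(a(s),b(s))=\Theta(a,b)$.

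Let $Y=Y_r^2$ and $Z=Z_r^2$ be the second components. By Proposition \ref{identity},
\[
\frac d{ds}\Theta(j^1(s),Y)=\frac d{ds}\Theta(j^1,Y(-s))=-\Theta(j^1(s),Z).
\]
Integrating gives
\begin{equation}\label{avg}
\Theta(\bar j^1_t,Z)=t^{-1}\big(\Theta(j^1,Y)-\Theta(j^1(t),Y)\big).
\end{equation}

Next we compare $\Theta$ with the inner product. Let $r\le t$, $L=4(v+3)t$, $0\le s\le t$, and let $b$ be $Y$ or $Z$. Then $b$ is a sum of $O(r)$ bounded terms of mean zero, supported in $[-3t,3t]$. Suppose $|y|>L$ and put $m=\max(|x|,|y|)$. One of the three points $x,y,0$ is separated from the other two by a gap of at least $m/2$. All three factors have mean zero, so \eqref{cluster} gives $|\om(j^1_x(s)S^3_yb)|\le Cre^{-\gamma m}$. Summing over $x$ and $|y|>L$,
\begin{equation}\label{theta}
\Theta(j^1(s),b)=\langle j^1(s),M_Lb\rangle+O(e^{-\gamma t}),
\end{equation}
uniformly in $s\in[0,t]$.

Fix $t_0>0$ and suppose $t\ge t_0$. By \eqref{avg}, \eqref{theta}, Lemma \ref{static} and the Cauchy--Schwarz inequality,
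\begin{align}
|\Theta(\bar j^1_{t_0},Z)|&\le|\Theta(\bar j^1_t,Z)|+|\Theta(\bar j^1_{t_0}-\bar j^1_t,Z)|\notag\\
&\le C\sqrt{r/t}+C\sqrt{t/r}\;\|\bar j^1_{t_0}-\bar j^1_t\|+Ce^{-\gamma t}.\label{twoterms}
\end{align}
The constants do not depend on $t_0$.

It remains to evaluate the left side. Put $q=\bar j^1_{t_0}$, and recall that $Z=U\sum_yg(y)(j_0^3S^1_y-j_0^1S^3_y)$. Expand each four-point function in truncated correlations. Since $|g|\le C/r$, the fourth-order ones contribute $O(1/r)$ for fixed $t_0$. By \eqref{sym}, the only pairing that survives the summation pairs $q$ with $j^1$ and $S^3$ with $S^3$. As $\sum g=2$,
\[
\lim_{r\to\infty}\Theta(q,Z)=-2U\chi\,\langle q,j^1\rangle .
\]
Take $t=nr$ in \eqref{twoterms} and let $r\to\infty$. We obtain
\[
2|U|\chi\,|\langle\bar j^1_{t_0},j^1\rangle|\le Cn^{-1/2}+Cn^{1/2}\|\bar j^1_{t_0}-\bar j^1_\infty\| .
\]
Now let $t_0\to\infty$, and then $n\to\infty$. This gives $|U|\chi D=0$, and $\chi>0$ by Proposition \ref{positive}. \epf

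\subsection{The divergence of the conductivity}

We bound the resolvent of $\delta$ from below by a trial observable, as Landim, Quastel, Salmhofer and Yau \cite{LQSY} did for the exclusion process. The trial observable $Y_r$ alone gives only a positive constant. We improve it by a correction built from the current itself. The result is a self-consistent inequality, a rigorous relative of the arguments in \cite{GV,Do1}. Put $G_t=\cG(1/t)$.

\begin{prop}\label{self}
There are $C$ and $T_0\ge1$ such that, for all $T\ge T_0$ and $t>0$,
\begin{equation}\label{selfc}
1\le C\,G_t\Big(\frac Tt+\frac{t\,(1+G_T)}{T^2}\Big).
\end{equation}
\end{prop}

\pf Let $r=\lceil8vT\rceil$ and $w=-\int_0^T(1-s/T)\,j(s)\,ds$. Integration by parts gives $\delta w=j-\bar j_T$. Let $\Psi$ be the third component of
\[
Y_r-U\sum_yg(y)\,w\times S_y .
\]
By Proposition \ref{identity} and the Leibniz rule, $\delta\Psi$ is the third component of
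\begin{equation}\label{dpsi}
U\sum_yg(y)\,\bar j_T\times S_y-U\sum_y\big(g(y+1)-g(y)\big)\,w\times j_y .
\end{equation}

Split $g$ into its parts $g_\pm$ on the two half-lines, and apply Lemma \ref{factor} to each of the resulting sums. Summation by parts gives $|\hat g_\pm(p)|\le C(1+r|p|)^{-4}$ for $|p|\le\pi$. Taking a difference of $g_\pm$ multiplies this bound by $|p|$. The time kernels of $\bar j_T$ and $w$ satisfy
\[
|\hat k(\lambda)|^2\le\frac{C}{1+T^2\lambda^2}\qquad\text{and}\qquad|\hat k(\lambda)|^2\le\frac{CT^2}{1+T^2\lambda^2},
\]
respectively. By Proposition \ref{harnack},
\[
\int\frac{d\nu_p(\lambda)}{1+T^2\lambda^2}=\frac{\cG(1/T,p)}T\le\frac CT\,(1+T^2p^2)^2(1+G_T).
\]
Integrating in $p$, and using Lemma \ref{static} and the trivial bound $G_T\le CT$, we find
\begin{align*}
\|\delta\Psi\|^2&\le C(1+G_T)\Big(\frac1{Tr}+\frac T{r^3}\Big)\le\frac{C(1+G_T)}{T^2},\\
\|\Psi\|^2&\le Cr+C(1+G_T)\,\frac Tr\le CT .
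\end{align*}

Lemma \ref{factor} also gives $\langle j^3,\Psi\rangle=\langle j^3,Y_r^3\rangle+O(e^{-\gamma r})$. By Proposition \ref{positive}, this has modulus at least $\kappa/2>0$ for large $T$. Since $\delta$ is skew-adjoint,
\[
|\langle j^3,\Psi\rangle|^2\le\|(\eps+\delta)^{-1}j^3\|^2\,\|(\eps-\delta)\Psi\|^2=\frac{\cG(\eps)}\eps\big(\eps^2\|\Psi\|^2+\|\delta\Psi\|^2\big).
\]
Taking $\eps=1/t$ gives \eqref{selfc}. \epf

\begin{thm}\label{super}
Let $U\ne0$, $B=0$, $\mu\in\R$ and $0\le\beta<\infty$. There is $c_0>0$ such that
\[
\cG(\eps)\ge c_0\,\eps^{-1/5}\quad(0<\eps\le1),\qquad\text{and}\qquad\limsup_{\eps\to0}\,\eps^{2-\sqrt3}\,\cG(\eps)>0 .
\]
\end{thm}

\pf Take $T=t$ in \eqref{selfc} and use $G_t\le Ct$. This shows that $G_t\ge1/C$ for $t\ge T_0$. So we may replace $1+G_T$ by $G_T$ in \eqref{selfc}.

The function $tG_t=\int(t^{-2}+\lambda^2)^{-1}d\nu_0$ is increasing. Thus $G_T\le tG_t/T$ for $T\le t$. For large $t$, the choice $T=t^{4/5}$ gives
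\[
1\le C\big(G_t\,t^{-1/5}+G_t^2\,t^{-2/5}\big).
\]
Hence $G_t\ge c_0t^{1/5}$ for large $t$. The bound extends to all $t\ge1$, because $G_t$ is continuous and positive.

Now let $\alpha=2-\sqrt3$, so that $\alpha^2-4\alpha+1=0$. Suppose that $G_t\le\eta t^\alpha$ for all large $t$. Take $T$ large and $t=T^{(3-\alpha)/2}$. Then $Tt^{\alpha-1}=1$ and $t^{1+\alpha}T^{\alpha-2}=1$. So \eqref{selfc} gives $1\le C(\eta+\eta^2)$, and $\eta$ cannot be arbitrarily small. \epf

\subsection{Finite chains, and the charge current}

Let $\Lambda=[-n,n]$ and $N=2n+1$. Using the dynamics of $H_\Lambda$, put $m^\pm_x(s)=\om_\Lambda\big(S^3_x(s)S^3_{\pm n}\big)$. These are the spin profiles produced by the two end spins.

\begin{thm}\label{finite}
Under the hypotheses of Theorem \ref{super}, $\sum_x|m^+_x(0)-m^-_x(0)|\ge\kappa-o(1)$ as $N\to\infty$. On the other hand, for all $t>0$,
\[
\sum_{x\in\Lambda}\Big|\frac1t\int_0^t\big(m^+_x(s)-m_x^-(s)\big)\,ds\Big|\le C\,\frac{N^{3/2}}t .
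\]
\end{thm}

\pf By (A), each initial profile decays exponentially away from its own end. By Proposition \ref{positive} and reflection, each has total mass $\kappa/2+o(1)$. This proves the first claim.

For the second, let $X=\sum_x\theta_xS^3_x$ with $|\theta_x|\le1$. By stationarity and Proposition \ref{identity},
\[
\int_0^t\sum_x\theta_x\big(m_x^+(s)-m_x^-(s)\big)\,ds=\tfrac12\,\om_\Lambda\big(X\,(Y^3_\Lambda(-t)-Y^3_\Lambda)\big).
\]
We have $\om_\Lambda(XX^*)\le CN$ by (A). So Lemma \ref{static} and the Cauchy--Schwarz inequality bound the right side by $CN^{3/2}$. Now optimize the $\theta_x$. \epf

Under diffusion the corresponding time would be of order $N^2$.

\begin{cor}\label{charge}
Let $\mu=0$, so that the chain is half filled. Let $U\ne0$, $B\in\R$ and $0\le\beta<\infty$. The charge current $i(c^\dagger_{x+1}c_x-c_x^\dagger c_{x+1})$ has zero Drude weight, and its Green--Kubo integral obeys both bounds of Theorem \ref{super}. Theorem \ref{finite} holds with $(n_x-1)/2$ in place of $S_x^3$.
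\end{cor}

\pf Apply the particle-hole transformation $c_{x\downarrow}\mapsto(-1)^xc^\dagger_{x\downarrow}$, $c_{x\uparrow}\mapsto c_{x\uparrow}$. It fixes $h_z$ and exchanges $n_x-1$ with $2S_x^3$. So it changes $(U,\mu,B)$ into $(-U,B,\mu)$, and it sends the charge current to $2j_x^3$. Now apply Theorems \ref{drude}--\ref{finite} with coupling $-U$ and chemical potential $B$. \epf

\section*{Appendix I: The lower bounds in Proposition \ref{positive}}

We use a world-line representation of the kind introduced for this model by Aizenman and Lieb \cite{AL}. At $\beta=0$ the bounds follow by direct evaluation, so let $\beta>0$.

Choose the occupation basis in which all up-spin creation operators precede all down-spin ones, each group in increasing order of sites. On an interval, every non-zero off-diagonal entry of $-H_\Lambda$ then equals $1$. Expand $e^{-\beta H_\Lambda}$ in a Dyson series in the hopping. This represents $\om_\Lambda$, on diagonal observables, as the time-zero marginal of a probability measure on histories that are periodic in $\tau\in\R/\beta\Z$. A history has finitely many hops, at distinct times, and its weight is $\exp(-\int\sum_xV_x\,d\tau)$. Since $B=0$, this weight depends only on the occupation numbers $n_x(\tau)$.

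Condition on these numbers. On the cylinder $\R\times\R/\beta\Z$, draw vertical segments wherever $n_x(\tau)=1$. At a hop, the occupation of each of the two sites involved changes by one. So exactly one segment begins or ends at each of them. Join these two endpoints horizontally. The result is a finite family of disjoint simple closed curves.

Orient a segment upward if it carries spin up, and downward otherwise. Up to reflection there are four kinds of hop:
\begin{itemize}
\item In $(1,0)\to(0,1)$ and $(2,1)\to(1,2)$, one segment ends and one begins. Their spins must agree.
\item In $(1,1)\to(0,2)$ and $(2,0)\to(1,1)$, both segments end or both begin. Their spins must be opposite.
\end{itemize}
In each case these spins determine which electron hops. So the admissible spin assignments are exactly the orientations of the curves, and they all have the same weight. Conditionally, the curves are therefore oriented independently and uniformly.

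For a curve $\ell$, let $w(\ell)$ be the sum of the signs of its crossings of the line $\tau=0$. Then $2M=\sum_\ell w(\ell)$. A simple closed curve separates the cylinder, so its crossings alternate in sign along this line. Hence $w(\ell)$ is either zero or equal to the sign of the rightmost crossing. A crossing at the end site $n$ is always the rightmost one. Averaging over orientations gives
\begin{align*}
\om_\Lambda(MS_n^3)&=\tfrac14\,\mathbb P\big(\text{a curve with }w\ne0\text{ passes through }(n,0)\big),\\
\om_\Lambda(M^2)&=\tfrac14\,\mathbb E\,\#\{\ell:w(\ell)\ne0\}.
\end{align*}

Suppose that site $x$ is singly occupied and that no hop occurs on the $k$ bonds adjacent to it, where $k\le2$. Then $\{x\}\times\R/\beta\Z$ is a curve with $w\ne0$. Let $H'$ be $H_\Lambda$ with those bonds removed. The probability of this event is
\[
\frac{{\rm Tr}\,(P_xe^{-\beta H'})}{{\rm Tr}\,e^{-\beta H_\Lambda}}=\varrho\,\frac{{\rm Tr}\,e^{-\beta H'}}{{\rm Tr}\,e^{-\beta H_\Lambda}}\ge\varrho\,e^{-2k\beta}.
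\]
Here we used that $\varrho$ is the probability of single occupancy for an isolated site, and that $\|h_z\|_{\rm op}=2$. Taking $x=n$, where $k=1$, gives $\om_\Lambda(MS^3_n)\ge\frac14\varrho e^{-2\beta}$. Summing over $x$ gives $\om_\Lambda(M^2)\ge\frac14|\Lambda|\varrho e^{-4\beta}$. \epf

\section*{Appendix II: The proofs of Lemma \ref{static} and Lemma \ref{factor}}

\noindent{\it Proof of Lemma \ref{static}.} Apart from the term $j_0$, both $Y_r^a$ and $rZ_r^a$ are sums of a bounded number of expressions
\[
b=\sum_{|d|\le2r}\varphi(d)\,u_0u'_d,\qquad|\varphi|\le C .
\]
Here $u,u'$ are components of $S$ or $j$ with different indices. In particular $\om(u_0u_d')=0$, by \eqref{sym}.

To bound $\|M_Lb\|^2$, we must sum the covariances of two triples $S^3_yu_0u'_d$, over their internal indices and their relative translation. Expand each covariance in truncated correlations. It is a sum over partitions of the six factors in which some block meets both triples. Blocks of size one vanish. Once the position of one factor in a block is fixed, the sum over the other positions in that block is bounded. There are three cases.
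\begin{itemize}
\item There are at most two blocks. Then at most one relative position is free, and it ranges over $O(L)$ values. The contribution is $O(L)$.
\item There are three pairs, each meeting both triples. Then the indices $(y,d)$ of one triple are free. The contribution is $O(Lr)$.
\item There are three pairs, and only one meets both triples. A pair $\{u_0,u'_d\}$ gives zero, so in each triple $S^3_y$ is paired with $u_0$ or $u_d'$. Only the index $d$ of each triple is free. The contribution is $O(r^2)$.
\end{itemize}
Thus $\|M_Lb\|^2\le CLr$.

The same expansion with four factors gives $\|b\|^2\le Cr$ and $\|M_Lj_0^a\|^2\le CL$. Finally, the expansion of $\om_\Lambda((Y_\Lambda^a)^2)$ has at most two blocks, and each contributes $O(|\Lambda|)$. \epf

\noindent{\it Proof of Lemma \ref{factor}.} We treat $\varphi$ supported on the right; the other case is symmetric. We apply \eqref{cluster} under the time integrals. Powers of $r$ and $T$ are absorbed in the exponentials.

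In $\om(j^3_x\,u\,b_y)$, one factor is separated from the other two by a gap of at least $\frac12\max(|x|,|y|)$. That factor has mean zero. Summing over $x$ and $y$ proves the first bound.

For the second, write
\[
\|\Phi\|^2=\sum_{x,y,y'}\varphi(y)\varphi(y')\,\big[\om(b_{x+y}u_xu\,b_{y'})-\om(b_yu)\,\om(u\,b_{y'})\big].
\]
The subtracted product is $O(e^{-\gamma r})$. We consider three ranges of $x$.
\begin{itemize}
\item If $|x|\le r/2$, both factors $u$ lie to the left of both factors $b$, with a gap of at least $r/2-1$. The bracket equals $\om(u_xu)\,\om(b_{x+y}b_{y'})+O(e^{-\gamma r})$.
\item If $r/2<|x|\le5r$, the leftmost factor is a $u$. It has mean zero and is isolated by a gap of at least $r/2$. The bracket is $O(e^{-\gamma r})$.
\item If $|x|>5r$, the two products are separated by at least $|x|/2$. The bracket is $O(e^{-\gamma|x|})$.
\end{itemize}
In the last two ranges, $\om(u_xu)=O(e^{-\gamma|x|})$ as well. Hence
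\[
\|\Phi\|^2=\sum_{x,y,y'}\varphi(y)\varphi(y')\,\om(u_xu)\,\om(b_{x+y}b_{y'})+O(e^{-\gamma r}).
\]
The Fourier transform of $x\mapsto\om(u_xu)$ is $\int|\hat k|^2d\nu_p\ge0$. That of $x\mapsto\om(b_xb)$ is bounded. Parseval's identity now gives the claim. \epf

\section{Conclusion}

At every positive temperature and every non-zero coupling, the half-filled Hubbard chain has zero Drude weight and infinite dc conductivity. It is therefore not a ballistic conductor, a normal conductor, or an ideal insulator. Both conclusions come from a non-local charge, and from the explicit defect in its conservation law when the antisymmetric summation is cut off.

The exact exponent remains open. Our value $2-\sqrt3\approx0.268$ is below the predicted $1/3$, and our only upper bound is $\cG(\eps)=o(1/\eps)$. The loss occurs in Proposition \ref{self}, where Lemma \ref{factor} lets us average the current only over times comparable to $r$. Averaging up to times of order $r^{3/2}$ would require control of correlations inside the light cone.

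The proofs use the model only through its symmetries and Propositions \ref{identity} and \ref{positive}. It would be interesting to find other integrable lattice models with non-abelian symmetry for which the boundary susceptibility in Proposition \ref{positive} has a definite sign, and models in which it vanishes at some temperature.

\end{document}
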